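\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\nN}{\mathbb{N}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nC}{\mathbb{C}}
\newcommand{\nK}{\mathbb{K}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}

\title{Divergence and undecidability in the classification of superattracting germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

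\begin{document}

\begin{abstract}
We construct polynomial superattracting germs that are formally but not analytically conjugate, over $\nC$ and over every other complete field with a non-trivial norm. This disproves a conjecture of \'Ecalle. We also show that, in a fixed large dimension, no algorithm decides whether two polynomial superattracting germs are conjugate, either formally or analytically. For holomorphic germs that need not be polynomial, the conjecture holds exactly in dimensions one and two.
\end{abstract}

\maketitle

\section*{Introduction}

A germ $f:(\nK^N,0)\to(\nK^N,0)$ over a complete normed field $\nK$ is \emph{superattracting} if its differential at the origin is nilpotent. In dimension one these germs are completely understood. Over $\nC$, B\"ottcher's theorem \cite{Bot} conjugates every non-zero one to a power map. Over algebraically closed fields of positive characteristic there are further invariants, and Ruggiero \cite{Rug15} found polynomial normal forms of explicit degree. In both cases the conjugacy class is determined by a finite computation, and formally conjugate germs are analytically conjugate.

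In higher dimensions B\"ottcher's theorem fails \cite{HP}, and classifying superattracting germs is an open problem; see \cite[\S 3.2]{Aba}. Since all the eigenvalues vanish, there are no small divisors, and one expects that there is at least no problem of convergence. This is the content of \emph{\'Ecalle's conjecture}, as stated in \cite[Introduction]{Rug15}: for every $N$, two superattracting germs of $(\nC^N,0)$ that are formally conjugate are analytically conjugate. It is supported by Favre's classification of rigid germs in dimension two \cite{Fav} and by its partial extension to higher dimensions \cite{Rug13}. The main convergence theorem of \cite{Rug15} is its one-dimensional analogue in positive characteristic.

We show that the conjecture is false, even for polynomial maps with integer coefficients.

\begin{introthm}\label{thm:A}
For every $N\geq 13$ there is a polynomial map $F_c$ in $N$ variables, with coefficients in $\nZ[c]$ and with no constant or linear terms, that has the following property. For every complete normed field $\nK$ and every $c\in\nK$:
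\begin{itemize}
\item the germs $F_c$ and $F_0$ are formally conjugate;
\item they are analytically conjugate if and only if $\abs{c}\leq 1$.
\end{itemize}
\end{introthm}

The map is written out in \eqref{eqn:explicit}. Over $\nC$, the pair $F_0,F_2$ is a counterexample.

The same mechanism lets a superattracting germ carry out an arbitrary computation. The three possible outcomes of the computation (acceptance, rejection, no answer) become the three possible relations between two germs.

\begin{introthm}\label{thm:B}
Let $S_+,S_-\subset\nN$ be disjoint recursively enumerable sets. There exist an integer $N$, a polynomial map $F$ in $N$ variables with integer coefficients, and a computable sequence of polynomial maps $F_{n,c}$ in $N$ variables with coefficients in $\nZ[c]$, all with no constant or linear terms, such that the following holds for every field $\nK$ and every $c\in\nK^*$.
\begin{enumerate}[(i)]
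\item If $n\in S_+$, then $F_{n,c}$ is conjugate to $F$ by a birational map which is an isomorphism near the origin.
\item If $n\in S_-$, then $F_{n,c}$ is not formally conjugate to $F$.
\item If $n\notin S_+\cup S_-$, then $F_{n,c}$ is formally conjugate to $F$. When $\nK$ is complete and normed, the two germs are analytically conjugate if and only if $\abs{c}\leq 1$.
\end{enumerate}
\end{introthm}

\begin{introcor}\label{cor:C}
There is a polynomial superattracting germ $F$ with integer coefficients such that the following holds, as $f$ ranges over the polynomial superattracting germs with integer coefficients in the same dimension.
\begin{enumerate}[(i)]
\item Over any field, it is undecidable whether $f$ is formally conjugate to $F$.
\item Over $\nC$, neither the set of $f$ analytically conjugate to $F$ nor its complement is recursively enumerable. The problem remains undecidable if $f$ is known to be formally conjugate to $F$.
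\item Over any algebraically closed field, there is no computable function $k$ such that conjugacy of the jets of $f$ and $F$ of order $k(\deg f)$ implies formal conjugacy.
\end{enumerate}
\end{introcor}

Abate and Raissy \cite{AR} gave a formal classification of superattracting germs of order two in the plane, and \cite[(OP10)]{Aba} asks for such a classification in higher dimensions. Our germs have order two, so in large dimension this problem has no effective solution.

If we allow transcendental germs, we can locate exactly where the conjecture breaks down.

\begin{introthm}\label{thm:D}
The formal and analytic classifications of superattracting holomorphic germs of $(\nC^N,0)$ coincide if and only if $N\leq 2$.
\end{introthm}

Like the conjecture, these statements concern all superattracting germs, with no assumption on the rank. The Jacobian determinant of each of our examples vanishes identically. Over $\nC$ this is necessary for divergence, by Proposition \ref{prop:dominant}. We do not know whether it is necessary for undecidability.

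The counterexample in dimension three is built on the classical examples of Osgood \cite{Osg} and Gabrielov \cite{Gab}. Shiota used them in a similar way to separate formal from analytic left-right equivalence (see \cite{Ker}). That phenomenon is transcendental: for polynomial germs, formal left-right equivalence does imply analytic left-right equivalence \cite{Shi,Ker}. Theorems \ref{thm:A} and \ref{thm:B} have a different source.

\medskip

That source is a linear functional equation of Mahler type,
\begin{equation}\label{eqn:mahler}
\sum_{i=0}^r b_i\cdot(V_i\circ g)=a\,V_0+h,
\end{equation}
where $g$ is a superattracting monomial map, $a$ and the $b_i$ are polynomials, $h$ is rational, and the $V_i$ are unknown power series. In one variable, the formal solutions of a Mahler equation in one unknown converge \cite{Bez}, and for linear equations they can be computed \cite{CDDM}. We show that for \eqref{eqn:mahler} in three variables, the solution can be unique and divergent, and its existence is undecidable. For linear partial differential equations, undecidability is due to Denef and Lipshitz \cite{DL}.

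We take $g(x,y,z)=(x^{d^2},y^d,y^{d-1}z)$. Since $g$ fixes $z/y$, the equation can be solved order by order in $z/y$, and each step applies a Cartier operator. This operator removes two base $d$ digits from the exponent of $x$, but only one from the exponent of $y$. Its effect on a fraction $y^m/(1-\gamma xy^{d^L})$ is to delete the lowest digit of $m$, to write two new digits at the top, and to replace $\gamma$ by $\gamma^{d^2}$. So the digits of $m$ behave like a queue, and a queue suffices to simulate a Turing machine. Meanwhile the degrees grow like $d^j$ and the coefficients like $c^{d^{2j}}$, which produces divergence. Finally, we attach to \eqref{eqn:mahler} two polynomial germs that are conjugate exactly when the equation has a solution.

\medskip

Section \ref{sec:basics} introduces Cartier operators and queue machines. Section \ref{sec:transfer} passes from Mahler equations to germs. Theorem \ref{thm:A} is proved in Section \ref{sec:A}, and Theorem \ref{thm:B} and its corollary in Section \ref{sec:B}. Section \ref{sec:low} proves Theorem \ref{thm:D} and ends with two questions.

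\section{Basics}\label{sec:basics}

All normed fields are complete. A power series $\sum a_\alpha t^\alpha$ over $\nK$ is \emph{analytic} if $\abs{a_\alpha}\leq C^{1+\abs{\alpha}}$ for some $C$. It is \emph{rational} if it is a quotient of two polynomials whose denominator does not vanish at $0$. A \emph{conjugacy} from $f$ to $\wt f$ is an invertible germ $\Phi$ with $\Phi\circ f=\wt f\circ\Phi$. We call it formal, analytic or rational if $\Phi$ and $\Phi^{-1}$ are of that kind.

For $d\geq 2$, set
\[
g_d(x,y,z)=(x^{d^2},y^d,y^{d-1}z),\qquad \sigma(V)=V\circ g_d.
\]
We regard $\nK[[x,y,z]]$ as a subring of $\nK[[x,y,\xi]]$ by setting $z=\xi y$. A series $\sum_j\xi^jW_j(x,y)$ lies in this subring if and only if $y^j$ divides $W_j$ for all $j$. The map $\sigma$ extends to an injective endomorphism of $\nK[[x,y,\xi]]$, with $\sigma(\xi)=\xi$.

The following operators are familiar from the theory of automatic sequences; see \cite{Chr}.

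\begin{defi}\label{def:cartier}
Let $W\in x^{1-d^2}y^{1-d}\nK[[x,y,\xi]]$. Sorting the exponents of $x$ modulo $d^2$ and those of $y$ modulo $d$, we can write in a unique way
\[
W=\sum_{0\leq i<d^2}\ \sum_{0\leq k<d}x^{-i}y^{-k}\,\sigma(\Lambda_{ik}W),\qquad \Lambda_{ik}W\in\nK[[x,y,\xi]].
\]
The $\Lambda_{ik}$ are the \emph{Cartier operators}.
\end{defi}

They are additive and satisfy $\Lambda_{ik}(\sigma(V)W)=V\Lambda_{ik}W$ for $V\in\nK[[x,y,\xi]]$. In particular they commute with multiplication by $\xi$.

\begin{defi}
A \emph{queue machine} consists of a finite alphabet $\Sigma$, a finite set $Q$ of working states, two further states $q_+,q_-$, and a map
\[
\delta:Q\times\Sigma\to(Q\cup\{q_+,q_-\})\times\Sigma^2.
\]
A \emph{configuration} is a pair $\kappa=(q,\lambda_0\cdots\lambda_{L-1})$ of a state and a word of length $L\geq 2$. If $q\in Q$ and $\delta(q,\lambda_0)=(q',\mu\nu)$, the \emph{successor} of $\kappa$ is
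\[
\kappa'=(q',\lambda_1\cdots\lambda_{L-1}\mu\nu).
\]
The machine stops when it reaches $q_+$ or $q_-$.
\end{defi}

It is classical that queues can simulate Turing machines (see \cite{SS}). We include the argument because our machines must write exactly two letters at each step.

\begin{lem}\label{lem:queue}
Let $S_+,S_-\subset\nN$ be disjoint recursively enumerable sets. There are a queue machine and a computable sequence of configurations $\kappa(n)$ such that the run starting at $\kappa(n)$ reaches $q_\pm$ if and only if $n\in S_\pm$.
\end{lem}
\begin{proof}
Take a one-tape Turing machine that accepts the inputs in $S_+$, rejects those in $S_-$, and runs forever on the others. Record its state as part of the content of the scanned cell. A configuration is then a word $c_1\cdots c_k$, surrounded by empty cells. The next one is $c'_0\cdots c'_{k+1}$, where $c'_i$ is a function of $c_{i-1},c_i,c_{i+1}$.

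Put the word $c_1\cdots c_k\#\#'$ in the queue. The state of the queue machine remembers the last two cells read, which initially count as empty. On reading $c_i$ the machine writes $c'_{i-1}$. On reading $\#$ it writes $c'_kc'_{k+1}$. On reading $\#'$ it writes $\#\#'$ and resets its memory. One such pass performs one step of the Turing machine. We go to $q_+$ or $q_-$ on reading a cell that carries the accepting or the rejecting state.

Finally, add a dummy letter, and use it to pad each output to length two. On reading a dummy letter, the machine keeps its state and writes two dummy letters. This only delays the simulation.
\end{proof}

\section{From Mahler equations to germs}\label{sec:transfer}

Let $t=(t_1,\ldots,t_n)$. In this section $g$ is any polynomial germ of $(\nK^n,0)$ with $dg_0=0$ such that $\sigma:V\mapsto V\circ g$ is injective on $\nK[[t]]$. We fix $a,b_0,\ldots,b_r\in\nK[t]$, with $r\geq 1$, and assume that
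\begin{equation}\label{eqn:hyp}
a\neq 0,\quad\text{and $b_0,b_1$ are linearly independent over $\sigma(\nK[[t]])$.}
\end{equation}

\begin{defi}\label{def:germ}
For $D,\ell\in\nK[t]$ with $D(0)\neq 0$, let $F[D,\ell]$ be the polynomial germ in the $n+r+7$ variables $t,s,u_0,u_1,u_2,v_1,v_2,w_0,\ldots,w_r$ given by
\begin{align*}
t&\mapsto g(t), & s&\mapsto s^2,\\
u_2&\mapsto 0, & v_2&\mapsto 0,\\
u_1&\mapsto s^2u_2, & v_1&\mapsto s^2v_2,\\
u_0&\mapsto su_2+s^2au_1+s^2\ell v_1, & w_0&\mapsto s\,\sigma(D)v_2+s^2Db_0v_1,\\
&& w_i&\mapsto s^2Db_iv_1\qquad(1\leq i\leq r).
\end{align*}
\end{defi}

Its differential at the origin is zero.

\begin{thm}\label{thm:transfer}
Set $h=\ell/D$, and consider equation \eqref{eqn:mahler}.
\begin{enumerate}[(a)]
\item If it has a formal, analytic or rational solution, then there is a conjugacy of the same kind from $F[1,0]$ to $F[D,\ell]$.
\item If $F[1,0]$ and $F[D,\ell]$ are formally (resp.\ analytically) conjugate, then it has a formal (resp.\ analytic) solution.
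\end{enumerate}
\end{thm}

Set $G(t,s)=(g(t),s^2)$, and extend $\sigma$ by $\sigma(s)=s^2$. Expanding in powers of $s$, we see that $\sigma$ is still injective, and that \eqref{eqn:hyp} still holds over $\nK[[t,s]]$.

Let $\mathcal R$ be the ring of formal, analytic or rational series in $(t,s)$. If $M,\wt M$ are square matrices over $\mathcal R$, a \emph{morphism} from $M$ to $\wt M$ is a matrix $P$ over $\mathcal R$ such that
\[
\wt MP=\sigma(P)M.
\]
Products of morphisms are morphisms, and so is the inverse of an invertible morphism. An invertible morphism gives the conjugacy $(t,s,\zeta)\mapsto(t,s,P\zeta)$ from $(G,sM\zeta)$ to $(G,s\wt M\zeta)$.

We write $\zeta$ for the variables $u_j,v_j,w_i$, and $\bu_j,\bv_j,\bw_i$ for the corresponding basis of the free $\mathcal R$-module $E$. Define $M_h$ by
\begin{align*}
M_h\bu_2&=s\bu_1+\bu_0, & M_h\bu_1&=sa\,\bu_0, & M_h\bu_0&=0,\\
M_h\bv_2&=s\bv_1+\bw_0, & M_h\bv_1&=s\sum_ib_i\bw_i+sh\,\bu_0, & M_h\bw_i&=0,
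\end{align*}
and set $f_h=(G,sM_h\zeta)$. Then $f_0=F[1,0]$. Let $T$ be the diagonal matrix that multiplies $\bv_1$ by $D$ and $\bv_2$ by $\sigma(D)$, and fixes the other basis vectors. Then $F[D,\ell]=(G,s\,\sigma(T)^{-1}M_hT\zeta)$, so $F[D,\ell]$ is rationally conjugate to $f_h$. It therefore suffices to prove the theorem for $f_0$ and $f_h$.

\begin{proof}[Proof of Theorem \ref{thm:transfer}.(a)]
Given a solution $(V_i)$, let $P$ fix the vectors $\bu_j$, and set
\[
P\bw_i=\bw_i+V_i\bu_0,\qquad P\bv_1=\bv_1+V_0\bu_1,\qquad P\bv_2=\bv_2+\sigma(V_0)\bu_2.
\]
This matrix is unipotent. The identity $M_hP=\sigma(P)M_0$ is clear on the $\bu_j$ and the $\bw_i$. On $\bv_2$, both sides equal $s\bv_1+\bw_0+\sigma(V_0)(s\bu_1+\bu_0)$. On $\bv_1$, it is equation \eqref{eqn:mahler} multiplied by $s\bu_0$.
\end{proof}

For the converse, write $E=E'\oplus E''$, where $E'$ is spanned by the $\bu_j$, and $E''$ by the $\bv_j$ and the $\bw_i$. The matrix $M_h$ preserves $E'$. The matrix $M''$ that it induces on $E/E'\cong E''$ does not depend on $h$. We also use the filtration
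\[
E_0=\langle\bu_0,\bw_0,\ldots,\bw_r\rangle\ \subset\ E_1=E_0+\langle\bu_1,\bv_1\rangle\ \subset\ E.
\]
Since $a$ and $b_0$ are non-zero, the formulas for $M_h$ give
\begin{equation}\label{eqn:filtration}
E_0=\ker M_h,\qquad E_1=M_h^{-1}(E_0).
\end{equation}

\begin{lem}\label{lem:split}
Let $\mathcal R$ be the formal or the analytic ring. Suppose there is a conjugacy of that kind from $f_0$ to $f_h$. Then there is a morphism $S:E''\to E$ from $M''$ to $M_h$ that preserves the filtration, and whose $E''$-component is the identity.
\end{lem}
\begin{proof}
Let $\Phi$ be the conjugacy. We have $f_0^3=f_h^3=(G^3,0)$, where the exponent denotes iteration. Hence $\zeta\circ\Phi\circ f_0^3=\zeta\circ f_h^3\circ\Phi=0$. As $\sigma$ is injective, $\zeta\circ\Phi$ vanishes on $\{\zeta=0\}$. So
\[
\Phi=\big(\phi(t,s)+O(\zeta),\ P_1(t,s)\zeta+O(\zeta^2)\big),
\]
with $\phi$ and $P_1$ invertible. The terms of order $0$ and $1$ in $\zeta$ in the conjugacy relation give
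\[
\phi\circ G=G\circ\phi,\qquad \sigma(P_1)\,sM_0=\big((sM_h)\circ\phi\big)P_1.
\]
Thus $P=P_1\circ\phi^{-1}$ is an invertible morphism from $L=(sM_0)\circ\phi^{-1}$ to $sM_h$.

We need no information about $\phi$, only the shape of $L$. It is block diagonal for $E'\oplus E''$, it kills $E_0$, and it maps $E_1$ into $E_0$. Moreover
\[
L\bu_2=\lambda_1\bu_1+\lambda_2\bu_0,\qquad L\bu_1=\lambda_3\bu_0,\qquad\text{with }\lambda_3\neq 0.
\]
From $sM_hP=\sigma(P)L$ and \eqref{eqn:filtration} we get $PE_0\subset E_0$, and then $PE_1\subset E_1$. So $P$ is block triangular for the filtration, and it induces invertible maps on the three graded pieces.

Let $X:E'\to E''$ and $Y:E''\to E''$ be the corresponding blocks of $P$. They are morphisms from $L|_{E'}$ and $L|_{E''}$ to $sM''$. We claim that $X$ induces zero on the graded pieces. Write
\[
X\bu_0=\sum_i\gamma_i\bw_i,\qquad X\bu_1\equiv\alpha\bv_1\bmod E_0,\qquad X\bu_2\equiv\beta\bv_2\bmod E_1.
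\]
Applying $sM''X=\sigma(X)L$ to $\bu_1$ gives $s^2\alpha b_i=\lambda_3\sigma(\gamma_i)$ for all $i$. Hence $b_1\sigma(\gamma_0)=b_0\sigma(\gamma_1)$, and $\gamma_0=0$ by \eqref{eqn:hyp}. It follows that $\alpha=0$, and then that all the $\gamma_i$ vanish. Applying the same relation to $\bu_2$ and reducing modulo $E_0$ gives $s^2\beta=\lambda_1\sigma(\alpha)=0$. This proves the claim.

On each graded piece, $P$ is therefore block triangular for $E'\oplus E''$. So $Y$ is invertible on each graded piece, hence invertible, and $Y^{-1}$ preserves the filtration. Then $S=P|_{E''}Y^{-1}$ is a morphism from $sM''$ to $sM_h$ with the required properties. It remains only to cancel $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}.(b)]
With $S$ as in Lemma \ref{lem:split}, write
\[
S\bw_i=\bw_i+W_i\bu_0,\qquad S\bv_1=\bv_1+W\bu_1+W'\bu_0,\qquad S\bv_2=\bv_2+\sum_jZ_j\bu_j.
\]
Apply $M_hS=\sigma(S)M''$ to $\bv_1$. The coefficient of $\bu_0$, divided by $s$, gives
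\[
h+aW=\sum_ib_i\,\sigma(W_i).
\]
Now apply the same relation to $\bv_2$. The coefficients of $\bu_1$ and $\bu_0$ give
\[
sZ_2=s\,\sigma(W),\qquad Z_2+saZ_1=s\,\sigma(W')+\sigma(W_0).
\]
Hence $\sigma(W)\equiv\sigma(W_0)$ modulo $s$, and so $W(t,0)=W_0(t,0)$. The series $V_i=W_i(t,0)$ therefore solve \eqref{eqn:mahler}.
\end{proof}

\section{Formal and analytic classifications differ}\label{sec:A}

Here we take $g=g_2=(x^4,y^2,yz)$.

\begin{prop}\label{prop:divergent}
For every $c\in\nK$, the equation
\begin{equation}\label{eqn:divergent}
\sum_{i=0}^3x^iy\,V_i(x^4,y^2,yz)=z\,V_0(x,y,z)+\frac{cxy^3}{1-cxy^2}
\end{equation}
has a unique solution in $\nK[[x,y,z]]^4$. If $\nK$ is normed, this solution is analytic if and only if $\abs{c}\leq 1$.
\end{prop}
\begin{proof}
After division by $y$, the equation reads
\[
\sum_{i=0}^3x^i\sigma(V_i)=\xi V_0+\sum_{n\geq 1}c^nx^ny^{2n}.
\]
The difference $(W_i)$ of two solutions satisfies $\sum_ix^i\sigma(W_i)=\xi W_0$. The four terms on the left have no monomial in common, and $\sigma$ preserves the order in $\xi$. So the left hand side has order $\min_i\operatorname{ord}_\xi W_i$, while the right hand side has order $1+\operatorname{ord}_\xi W_0$. This forces all the $W_i$ to vanish.

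For existence, set
\[
V_i=\sum_{j\geq 0}\ \sum_{\substack{n\geq 1\\ n\equiv i\ (4)}}c^{4^jn}\,\xi^j\,x^{(n-i)/4}\,y^{2^jn}.
\]
Since $2^jn\geq j$, these series lie in $\nK[[x,y,z]]$. We have
\[
\sum_{i=0}^3x^i\sigma(V_i)=\sum_{j\geq 0}\sum_{n\geq 1}c^{4^jn}\xi^jx^ny^{2^{j+1}n},\qquad
\xi V_0=\sum_{j\geq 1}\sum_{n\geq 1}c^{4^jn}\xi^jx^ny^{2^{j+1}n},
\]
so the equation holds.

Every non-zero coefficient of $V_i$ is a power of $c$, so the solution is analytic if $\abs{c}\leq 1$. On the other hand, $V_0$ contains the terms
\[
c^{4^{j+1}}\,x\,y^{2^{j+2}-j}z^j,
\]
of total degree $2^{j+2}+1$. It therefore diverges if $\abs{c}>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Equation \eqref{eqn:divergent} has the form \eqref{eqn:mahler}, with $n=r=3$ and
\[
a=z,\qquad b_i=x^iy,\qquad D=1-cxy^2,\qquad\ell=cxy^3.
\]
Condition \eqref{eqn:hyp} holds, because the exponents of $x$ in the image of $\sigma$ are multiples of $4$. Set $F_c=F[D,\ell]$, so that $F_0=F[1,0]$. Explicitly, $F_c$ is the map in $13$ variables
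\begin{equation}\label{eqn:explicit}
\begin{aligned}
(x,y,z,s)&\mapsto(x^4,\ y^2,\ yz,\ s^2),\\
(u_2,u_1,u_0)&\mapsto(0,\ s^2u_2,\ su_2+s^2zu_1+cs^2xy^3v_1),\\
(v_2,v_1)&\mapsto(0,\ s^2v_2),\\
w_0&\mapsto s(1-cx^4y^4)v_2+s^2y(1-cxy^2)v_1,\\
w_i&\mapsto s^2x^iy(1-cxy^2)v_1\qquad(i=1,2,3).
\end{aligned}
\end{equation}
For $N=13$, the theorem follows from Theorem \ref{thm:transfer} and Proposition \ref{prop:divergent}.

For $N>13$, add to $g$ new variables $t_k\mapsto t_k^2$. Condition \eqref{eqn:hyp} is preserved. A solution in the larger ring gives a solution of the same kind in the smaller one, by setting the new variables equal to zero. So the same argument applies.
\end{proof}

\begin{rmk}
For polynomial germs over a number field, analytic conjugacy thus depends on the place, even among the archimedean ones. For example, $F_{1-\sqrt2}$ is holomorphically conjugate to $F_0$, while $F_{1+\sqrt2}$ is not.
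\end{rmk}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Fix a queue machine as in Lemma \ref{lem:queue}. Rename its letters so that $\Sigma=\{2,4,\ldots,2K\}$. Give the states $q\in Q\cup\{q_+\}$ distinct codes $e(q)\in 2K\nN$, and set $e(q_-)=1$. The numbers $e(q)+\lambda$, for $q\neq q_-$ and $\lambda\in\Sigma$, are then even and pairwise distinct. Choose an \emph{even} integer $d$ larger than every $e(q)+\lambda$, and take $g=g_d$.

To a configuration $\kappa=(q,\lambda_0\cdots\lambda_{L-1})$ and to $\gamma\in\nK^*$ we attach
\[
m(\kappa)=e(q)+\sum_{i=0}^{L-1}\lambda_id^i,\qquad R(\kappa,\gamma)=\frac{y^{m(\kappa)}}{1-\gamma xy^{d^L}}.
\]
Note that $d^{L-1}\leq m(\kappa)<d^L$. The program of the machine is encoded in the Laurent polynomial
\[
A=\sum_{(q,\lambda)\in Q\times\Sigma}x^{-(\mu+d\nu)}\,y^{de(q')-e(q)-\lambda},\qquad\text{where }(q',\mu\nu)=\delta(q,\lambda).
\]
The exponents of $y$ in $A$ are even, larger than $-d$, and pairwise distinct modulo $d$. In particular $A\neq 0$ in every characteristic. The exponents of $x$ are larger than $-d^2$, so the Cartier operators can be applied to any multiple of $A$ by a power series.

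\begin{lem}\label{lem:step}
Let $\kappa=(q,\lambda_0\cdots\lambda_{L-1})$ and $W=A\cdot R(\kappa,\gamma)$.
\begin{enumerate}[(a)]
\item Every $\Lambda_{ik}W$ is rational.
\item If $q\in Q$, then $\Lambda_{00}W=\gamma^{l}R(\kappa',\gamma^{d^2})$ for some $l\in\nN$, where $\kappa'$ is the successor of $\kappa$. If $q=q_+$, then $\Lambda_{00}W=0$.
\item If $q\neq q_-$, then $\Lambda_{ik}W=0$ for all odd $k$. If $q=q_-$, then $\Lambda_{ik}W\neq 0$ for some $i$ and some odd $k$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $m=m(\kappa)$. Since $(\gamma xy^{d^L})^{d^2}=\sigma(\gamma^{d^2}xy^{d^{L+1}})$, we have
\[
W=\frac{B}{\sigma\big(1-\gamma^{d^2}xy^{d^{L+1}}\big)},\qquad B=A\,y^m\sum_{l=0}^{d^2-1}\gamma^lx^ly^{ld^L}.
\]
Hence $\Lambda_{ik}W=\Lambda_{ik}B/(1-\gamma^{d^2}xy^{d^{L+1}})$, which proves (a).

To compute $\Lambda_{00}B$, we look for the terms of $B$ in which the exponent of $y$ is divisible by $d$ and the exponent of $x$ by $d^2$. As $m\equiv e(q)+\lambda_0$ modulo $d$, there is no such term if $q=q_+$. If $q\in Q$, the first condition selects the monomial of $A$ indexed by $(q,\lambda_0)$, and the second then selects $l=\mu+d\nu$. The resulting term is
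\[
\gamma^l\,y^{de(q')+m-e(q)-\lambda_0+(\mu+d\nu)d^L}=\gamma^l\,\sigma\big(y^{m(\kappa')}\big).
\]
The word of $\kappa'$ has length $L+1$, so (b) follows.

Finally, $W\neq 0$, and all the exponents of $y$ in $W$ have the parity of $m$. The integer $m$ is odd exactly when $q=q_-$. Since $d$ is even, this gives (c).
\end{proof}

Given a configuration $\kappa_0$ and $c\in\nK^*$, consider the equation
\begin{equation}\label{eqn:machine}
\sum_{0\leq i<d^2}\ \sum_{\substack{0\leq k<d\\ k\text{ even}}}x^{-i}y^{-k}\,\sigma(V_{ik})=A\cdot\big(\xi V_{00}+R(\kappa_0,c)\big),
\end{equation}
with unknowns $V_{ik}\in\nK[[x,y,z]]$.

\begin{prop}\label{prop:machine}
Consider the run of the machine starting at $\kappa_0$.
\begin{enumerate}[(i)]
\item If it reaches $q_+$, then \eqref{eqn:machine} has a rational solution.
\item If it reaches $q_-$, then \eqref{eqn:machine} has no formal solution.
\item If it never stops, then \eqref{eqn:machine} has a unique formal solution. When $\nK$ is normed, this solution is analytic if and only if $\abs{c}\leq 1$.
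\end{enumerate}
\end{prop}
\begin{proof}
We first relax the problem. We allow odd values of $k$ in the sum, and look for the $V_{ik}$ in $\nK[[x,y,\xi]]$. Set $U=\xi V_{00}+R(\kappa_0,c)$. By Definition \ref{def:cartier}, the relaxed equation says that $V_{ik}=\Lambda_{ik}(AU)$ for all $i,k$. In particular
\[
U=R(\kappa_0,c)+\xi\,\Lambda_{00}(AU).
\]
So the relaxed equation has exactly one solution, namely
\[
V_{ik}=\sum_{j\geq 0}\xi^j\Lambda_{ik}(AU_j),\qquad\text{where}\quad U_0=R(\kappa_0,c),\quad U_{j+1}=\Lambda_{00}(AU_j).
\]
Equation \eqref{eqn:machine} is solvable if and only if these series vanish for odd $k$ and lie in $\nK[[x,y,z]]$.

Let $\kappa_0,\kappa_1,\ldots$ be the run, and let $L\geq 2$ be the length of the word of $\kappa_0$. By Lemma \ref{lem:step}.(b), as long as $\kappa_j$ is defined we have
\begin{equation}\label{eqn:run}
U_j=c^{l_j}R\big(\kappa_j,c^{d^{2j}}\big)\qquad\text{for some }l_j\in\nN.
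\end{equation}
If the run reaches $q_-$, Lemma \ref{lem:step}.(c) shows that $V_{ik}\neq 0$ for some odd $k$. This proves (ii).

Otherwise, every $U_j$ either has the form \eqref{eqn:run} with a state other than $q_-$, or is zero. The latter happens exactly after the run has reached $q_+$. Hence $V_{ik}=0$ for odd $k$. The word of $\kappa_j$ has length $L+j$, so $m(\kappa_j)\geq d^{j+1}$. The exponents of $y$ in $AU_j$ therefore exceed $d^{j+1}-d$, and those in $\Lambda_{ik}(AU_j)$ exceed $d^j-1\geq j$. So the $V_{ik}$ lie in $\nK[[x,y,z]]$, and they form the unique solution of \eqref{eqn:machine}.

If the run reaches $q_+$, the sum over $j$ is finite. By Lemma \ref{lem:step}.(a) and the divisibility by $y^j$ just proved, each of its terms is a rational series in $(x,y,z)$. This proves (i).

Suppose the run never stops. Each coefficient of $V_{ik}$ is a sum of at most $\operatorname{Card}(Q\times\Sigma)$ powers of $c$, so the solution is analytic if $\abs{c}\leq 1$. On the other hand, by \eqref{eqn:run} the series $V_{00}=\sum_{j\geq 1}\xi^{j-1}U_j$ contains the terms
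\[
c^{\,l_j+d^{2j}}\,\xi^{j-1}\,x\,y^{m(\kappa_j)+d^{L+j}}.
\]
Their total degree in $(x,y,z)$ is at most $2d^{L+j}$. So $V_{00}$ diverges if $\abs{c}>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $\kappa_0=\kappa(n)$ as in Lemma \ref{lem:queue}, and multiply \eqref{eqn:machine} by $x^{d^2}y^d$. We obtain an equation of the form \eqref{eqn:mahler}, in which $V_{00}$ plays the role of $V_0$, with
\[
a=x^{d^2}y^{d-1}zA,\qquad b_{ik}=x^{d^2-i}y^{d-k},
\]
\[
D=1-cxy^{d^L},\qquad\ell=x^{d^2}y^{d+m(\kappa(n))}A.
\]
All four are polynomials. Condition \eqref{eqn:hyp} holds for the pair $b_{00},b_{10}$, since their exponents of $x$ differ modulo $d^2$. The data $g$, $a$ and $b_{ik}$ depend on neither $n$ nor $c$, while $D$ and $\ell$ are computable from $n$. Set $F=F[1,0]$ and $F_{n,c}=F[D,\ell]$, and combine Theorem \ref{thm:transfer} with Proposition \ref{prop:machine}.
\end{proof}

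\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $H\subset\nN$ be recursively enumerable and not recursive. Apply Theorem \ref{thm:B} to $S_+=2H$ and $S_-=2H+1$.

Over any field, $F_{2n+1,1}$ is formally conjugate to $F$ if and only if $n\notin H$. This proves (i).

Over $\nC$, the germ $F_{2n+1,1}$ is analytically conjugate to $F$ if and only if $n\notin H$. The germ $F_{2n,2}$ is always formally conjugate to $F$, and it is analytically conjugate to $F$ if and only if $n\in H$. This proves (ii).

Conjugacy of two jets of a given order amounts to the solvability of a finite system of polynomial equations with integer coefficients. This is decidable over an algebraically closed field. A function $k$ as in (iii) would therefore contradict (i).
\end{proof}

\section{Holomorphic germs in low dimensions}\label{sec:low}

From now on $\nK=\nC$. We first give the counterexample for Theorem \ref{thm:D}.

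\begin{prop}\label{prop:three}
For every $N\geq 3$ there are two entire self-maps of $\nC^N$, with no constant or linear terms, whose germs at $0$ are formally but not analytically conjugate.
\end{prop}
\begin{proof}
We use the following variant of Osgood's map:
\[
\varphi(x,y)=(x^2,xy,xye^y).
\]
It pulls back $x^iy^jz^k$ to $x^{2i+j+k}y^{j+k}e^{ky}$. The functions $y^le^{ky}$ are linearly independent, so $u\mapsto u\circ\varphi$ is injective on $\nC[[x,y,z]]$.

Following Gabrielov \cite{Gab}, we construct a divergent $u$ such that $u\circ\varphi$ is entire. Give $x,y,z$ the weights $2,1,1$. The weighted homogeneous polynomials of weight $2n$ form a space of dimension $(n+1)^2$. So there is such a polynomial $P_n$, whose coefficients have moduli summing to $1$, with
\[
P_n\circ\varphi=x^{2n}E_n(y),\qquad\operatorname{ord}_0E_n\geq n^2.
\]
For $R\geq 1$ we have $\abs{E_n}\leq(2R)^{2n}e^{4nR}$ on $\{\abs{y}\leq 2R\}$. By the Schwarz lemma, $\abs{E_n}\leq 2^{-n^2}(2R)^{2n}e^{4nR}$ on $\{\abs{y}\leq R\}$. Hence $u=\sum_{n\geq 2}n!\,P_n$ diverges, while $u\circ\varphi$ is entire.

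In coordinates $(x,y,z,w)\in\nC^3\times\nC^{N-3}$, set
\[
f=(\varphi(x,y),0),\qquad\Phi=(x,y,z+u(x,y,z),w).
\]
Then $\wt f=\Phi\circ f\circ\Phi^{-1}=(x^2,xy,xye^y+u\circ\varphi,0)$ is entire. Every formal conjugacy from $f$ to $\wt f$ has the form $\Phi\circ\Psi$, where $\Psi$ commutes with $f$. The components of $\Psi$ satisfy
\[
\Psi_1\circ f=\Psi_1^2,\qquad\Psi_2\circ f=\Psi_1\Psi_2,\qquad\Psi_3\circ f=\Psi_1\Psi_2e^{\Psi_2}.
\]
The left hand sides depend only on $(x,y)$, hence so do $\Psi_1$ and $\Psi_2$.

The first relation shows that $\Psi_1=xv$, where $v$ is a unit with $v(x^2,xy)=v^2$. Then $v(0)=1$, and comparing the orders of $v(x^2,xy)-1$ and $v^2-1$ gives $v=1$. The second relation becomes $\Psi_2(x^2,xy)=x\Psi_2$. Linear forms satisfy it, while a non-zero solution of order $n$ requires $2n=n+1$. So $\Psi_2=\alpha y+\beta x$, with $\alpha\neq 0$.

In the third relation, the coefficient of $x$ shows that $\alpha ye^{\alpha y}$ is a linear combination of $y$ and $ye^y$. So $\alpha=1$. The coefficient of $x^2$ then shows that $\beta(1+y)e^y$ is a linear combination of $1$, $y^2$, $y^2e^y$ and $y^2e^{2y}$. So $\beta=0$. By injectivity, $\Psi_3(x,y,z,0)=z$.

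The third component of $\Phi\circ\Psi$ therefore restricts to $z+u$ on $\{w=0\}$, and it diverges.
\end{proof}

The positive part of Theorem \ref{thm:D} splits according to the generic rank. In maximal rank we use a majorant argument, in the spirit of those of \cite{Bez,Rug15} in one variable. It does not depend on the dimension.

\begin{prop}\label{prop:dominant}
Let $f,\wt f$ be superattracting holomorphic germs of $(\nC^N,0)$, with $\det d\wt f\not\equiv 0$. Then every formal conjugacy $\Phi$ from $f$ to $\wt f$ converges.
\end{prop}
\begin{proof}
Passing to iterates, we may assume that $df_0=0$. Let $\mu\geq 1$ be the order of $\det d\wt f\circ\Phi$, let $J_\mu$ be its initial form, and set $k=\mu+1$. Put $\norm{v}_r=\sum_\alpha\abs{v_\alpha}r^{\abs{\alpha}}$, taking the maximum over the components when $v$ is a vector. Make a generic linear change of coordinates in the source, and then rescale $x_2,\ldots,x_N$. We may thus assume that the coefficient of $x_1^\mu$ in $J_\mu$ has modulus larger than the sum of the moduli of the other coefficients. Then
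\begin{equation}\label{eqn:division}
\norm{J_\mu v}_r\geq\varepsilon r^\mu\norm{v}_r
\end{equation}
for some $\varepsilon>0$, all $r>0$ and all polynomials $v$.

Write $\Phi=\Psi+u$, where $\Psi$ is a polynomial of degree $<k$ and $\operatorname{ord}u\geq k$. Then $\det d\wt f\circ\Psi=J_\mu+J'$, with $\operatorname{ord}J'>\mu$. Expand $\wt f(\Psi+u)$ in $u$, and multiply the conjugacy relation by the adjugate $B$ of the matrix $d\wt f\circ\Psi$. We get
\[
J_\mu u=\Theta(u),\qquad\Theta(v):=\theta-J'v+B\cdot(v\circ f)+\rho(x,v),
\]
where $\theta$ and $\rho$ are analytic, and $\rho$ has order at least $2$ in $v$. The equation itself shows that $\operatorname{ord}\theta\geq k+\mu$.

Let $u_n$ be the Taylor polynomial of $u$ of degree $n$. For $n\geq k$, the order of $\Theta(u)-\Theta(u_{n-1})$ is at least $\min(n+\mu+1,2n,n+k)>n+\mu$. So $J_\mu u_n$ is a truncation of $\Theta(u_{n-1})$.

Suppose that $r$ is small, $\operatorname{ord}v\geq k$ and $\norm{v}_r\leq r^{k-1/2}$. Since $\norm{f}_r=O(r^2)$, we have $\norm{v\circ f}_r=O(r^k)\norm{v}_r$. The four terms of $\Theta(v)$ then have norms
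\[
O(r^{k+\mu}),\qquad O(r^{k+\mu+1/2}),\qquad O(r^{2k-1/2}),\qquad O(r^{2k-1}),
\]
with constants independent of $v$. As $2k-1=k+\mu$, we get $\norm{\Theta(v)}_r\leq Cr^{k+\mu}$. Fix $r$ so small that $C\varepsilon^{-1}r^{1/2}\leq 1$. By \eqref{eqn:division} and induction from $u_{k-1}=0$, we obtain $\norm{u_n}_r\leq r^{k-1/2}$ for all $n$.
\end{proof}

\begin{prop}\label{prop:rankone}
Let $f,\wt f$ be formally conjugate superattracting holomorphic germs of $(\nC^2,0)$, with $f\neq 0$ and $\det df\equiv 0$. Then they are analytically conjugate.
\end{prop}
\begin{proof}
Choose a line through $0$ on which $f$ is not constant. Its image is an irreducible curve germ $\Gamma=\{P=0\}$, with $P$ irreducible. Near a general point of the line, $f$ has constant rank one, so $P\circ f$ vanishes there. Hence $P\circ f\equiv 0$. Thus $f=\gamma\circ h$, where $\gamma:(\nC,0)\to(\nC^2,0)$ is the normalization of $\Gamma$, and $h$ is a non-zero holomorphic function. Likewise $\wt f=\wt\gamma\circ\wt h$. We shall use that every formal (resp.\ analytic) series in one variable of large enough order is the pull-back by $\gamma$ of a formal (resp.\ analytic) series, and similarly for $\wt\gamma$.

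The kernel of $f^*$ on formal series is generated by $P$. A formal conjugacy $\Phi$ therefore induces an isomorphism between the completed local rings of the two curves. It lifts to a formal automorphism $\phi$ of $(\nC,0)$, and
\begin{equation}\label{eqn:pair}
\Phi\circ\gamma=\wt\gamma\circ\phi,\qquad\wt h\circ\Phi=\phi\circ h.
\end{equation}
The second relation holds because its two sides agree after composition with $\wt\gamma$, so that all their large powers agree. Conversely, any invertible $\Phi$ that satisfies \eqref{eqn:pair} for some $\phi$ is a conjugacy.

\emph{Suppose first that $\phi$ converges.} Subtracting a Taylor polynomial of $\Phi$ of high degree, we find an analytic $\Phi_0$ with $\Phi_0\circ\gamma=\wt\gamma\circ\phi$. Then $\Phi=\Phi_0+PW$, where $W$ is a formal solution of the analytic equation
\[
\wt h(\Phi_0+PW)=\phi\circ h.
\]
By Artin's theorem \cite{Art}, a formal solution of an analytic system agrees to any given order with a convergent solution. A convergent $W$ with the same constant term gives an analytic conjugacy.

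It remains to arrange that $\phi$ converges. The one-dimensional germs $h\circ\gamma$ and $\wt h\circ\wt\gamma$ are superattracting, and by \eqref{eqn:pair} they are conjugate by $\phi$. If they are non-zero, $\phi$ converges by Proposition \ref{prop:dominant}.

\emph{Suppose now that $h\circ\gamma=0$,} so that $P$ divides $h$. We claim that for every formal $\psi(t)=t+O(t^K)$, with $K$ large enough, there is a formal automorphism $\Psi$ such that
\[
\Psi\circ\gamma=\gamma\circ\psi,\qquad h\circ\Psi=\psi\circ h.
\]
Granting this, choose $\psi$ so that $\phi\circ\psi$ is a Taylor polynomial of $\phi$. Then $(\Phi\circ\Psi,\phi\circ\psi)$ satisfies \eqref{eqn:pair}, and we are in the previous case.

To prove the claim, write $\psi=\exp(\eta(t)\partial_t)$ with $\operatorname{ord}\eta\geq K$. It is enough to find a formal vector field $V$ of order at least $2$ with $V(h)=\eta\circ h$ and $V\circ\gamma=\eta\gamma'$, and to take $\Psi=\exp V$.

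The function $h$ vanishes on its critical set. By the Nullstellensatz, there are an integer $e$ and a vector field $V_0$ with $V_0(h)=h^e$. For $K\geq e+2$, the field $V_1=(\eta(h)/h^e)V_0$ is divisible by $h^2$, and it satisfies $V_1(h)=\eta\circ h$ and $V_1\circ\gamma=0$.

Let $X$ be the Hamiltonian vector field of $h$, divided by the largest possible power of $P$. Then $X(h)=0$ and $X\circ\gamma\neq 0$. Writing $h=P^lh_1$ with $h_1$ prime to $P$, we get $lh_1X(P)=-PX(h_1)$. So $P$ divides $X(P)$, and $X\circ\gamma=\chi\gamma'$ for a non-zero meromorphic germ $\chi$. For $K$ large, $\eta/\chi=\tau\circ\gamma$ for a formal series $\tau$ of order at least $2$. The field $V=V_1+\tau X$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
For $N\geq 3$, apply Proposition \ref{prop:three}. For $N\leq 2$, the conditions $f=0$ and $\det df\equiv 0$ are invariant under formal conjugacy. The zero germ is conjugate only to itself, and Propositions \ref{prop:dominant} and \ref{prop:rankone} cover the other cases.
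\end{proof}

By Theorems \ref{thm:A} and \ref{thm:D}, the first dimension in which \'Ecalle's conjecture fails for polynomial germs lies between $3$ and $13$.

\begin{quest}
What is this dimension? In particular, are formally conjugate polynomial superattracting germs of $(\nC^3,0)$ analytically conjugate?
\end{quest}

Equation \eqref{eqn:machine} has more unknowns than equations, and the extra unknowns are what makes the Cartier operators appear. When the Jacobian determinant is not identically zero, the proof of Proposition \ref{prop:dominant} shows that a conjugacy is determined by a finite jet. Our construction has no room to operate there.

\begin{quest}
Is conjugacy decidable for polynomial superattracting germs with rational coefficients whose Jacobian determinant is not identically zero?
\end{quest}

\end{document}
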